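\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\wS}{\widehat{S}}
\newcommand{\wX}{\widehat{X}}

\title{Rational homology balls and Lagrangian spheres in rigid complex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a Stein 4--manifold with torsion first Chern class embeds symplectically in a rigid complex surface with ample canonical class. In particular, such surfaces contain Lagrangian spheres that are not vanishing cycles, which answers a question of Donaldson in complex dimension two. They also contain the rational homology balls of all Wahl type plumbing trees, although they have no degenerations to the corresponding singularities.
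\end{abstract}

\maketitle

\section{Introduction}

The rational blow-down of R. Fintushel and R. Stern \cite{FS1} is modelled on the smoothing of a surface singularity whose Milnor fiber is a rational homology ball. So is the blow-down along Wahl type trees \cite{Wa,SSW}, which M. Michalogiorgaki \cite{Mi} used to construct exotic rational surfaces and which D. Gay and A. Stipsicz \cite{GaSt} showed to be symplectic. Y. Lee and J. Park \cite{LP} realized blow-downs of the first kind as smoothings of projective surfaces. It is natural to ask how closely the symplectic operation follows the algebraic one. The local side is now well understood: the singularities with such a smoothing have been classified \cite{BPSS,PS}, and some Stein rational balls fill links of other singularities \cite{BPS}.

The global question is whether a rational ball lying symplectically in a complex surface must come from a degeneration of that surface; compare \cite{ES}. For the simplest Milnor fiber, $T^*S^2$, this is the question of S. Donaldson \cite{Do}: is every Lagrangian sphere in a projective manifold a vanishing cycle? F. Greer \cite{Gr} found counterexamples among Calabi--Yau threefolds. To our knowledge the case of surfaces has remained open.

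We show that the answer is negative for spheres and for all rational balls. In fact the absence of degenerations places no restriction at all on the Stein domains that a surface can contain. When $K_S$ is ample, we give $S$ a K\"ahler form in the class $c_1(K_S)$. By Moser's theorem all of these forms are symplectomorphic.

\begin{theorem}\label{main}
For a Stein domain $M$ of complex dimension two, the following are equivalent.
\begin{itemize}
\item[(a)] $c_1(M)$ is a torsion class.
\item[(b)] After rescaling its symplectic form, $M$ embeds symplectically in a smooth projective surface $S$ with $K_S$ ample.
\item[(c)] The same holds for a surface $S$ which in addition has $H^1(S,T_S)=0$ and is not a smoothing of any singular projective surface with only rational singularities.
\end{itemize}
\end{theorem}

Section 2 embeds $M$ in a branched cover of $\C^2$ along real lines. Section 3 finds this cover inside a closed surface, and Section 4 proves that the surface is rigid and draws the consequences. Our surfaces have infinite fundamental group. We do not settle the simply connected case, and we obtain no new smooth structures on rational surfaces.

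\section{Stein domains and covers branched along lines}

We first recall how Stein domains are compared, and then show that one explicit family of affine surfaces contains all the domains we need. We refer to \cite{CE} for the symplectic background and to \cite{Fo} for Cartan's theorems and the Oka--Grauert principle.

\subsection{Stein domains}

For a strictly plurisubharmonic function $\varphi$, put $\omega_\varphi=\frac{i}{2\pi}\partial\bar\partial\varphi$. A \emph{Stein domain} is a regular sublevel set $W=\{\varphi\le c\}$ of an exhausting strictly plurisubharmonic function on a complex surface. It need not be connected. With the form $\omega_\varphi$ it is a Liouville domain.

\begin{definition}
For symplectic 4--manifolds we write $(M,\omega)\prec(M',\omega')$ if $(M,\varepsilon\omega)$ embeds symplectically in $(M',\omega')$ for some $\varepsilon>0$.
\end{definition}

This relation is transitive.

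\begin{lemma}\label{compare}
\begin{itemize}
\item[(a)] If $W_s$, $s\in[0,1]$, is a smooth family of Stein domains, then $W_0\prec W_1$.
\item[(b)] Let $W=\{\varphi\le c\}$ be a Stein domain, $\rho$ another strictly plurisubharmonic function defined near $W$, and $M$ a compact domain in the interior of $W$. Then $(M,\omega_\rho)\prec(W,\omega_\varphi)$.
\end{itemize}
\end{lemma}

\begin{proof}
The completions of homotopic Liouville domains are symplectomorphic \cite[Proposition 11.8]{CE}. The backward Liouville flow moves any compact subset of a completion into the domain and multiplies the form by a constant. This proves (a), for any homotopy of Liouville domains.

For (b), choose $c'<c$ with $M\subset\{\varphi<c'\}$, and let $\chi$ be a regularized maximum of $\rho$ and $\lambda(\varphi-c')$. For large $\lambda$ the function $\chi$ equals $\rho$ near $M$ and $\lambda(\varphi-c')$ near $\partial W$. The functions $(1-s)\chi+s\varphi$ are strictly plurisubharmonic and give a homotopy of Liouville structures on $W$. Hence $(M,\omega_\rho)\subset(W,\omega_\chi)\prec(W,\omega_\varphi)$.
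\end{proof}

\subsection{The model surfaces}

Let $k\ge3$, and let $\ell_1,\dots,\ell_k$ be affine functions on $\C^2$ with real coefficients. We assume that they are \emph{in general position}: no two of the lines $\ell_i=0$ are parallel and no three are concurrent. Fix $n\ge2$ and a divisor $d$ of $n$. Write $z^n=(z_1^n,\dots,z_k^n)$ and $\ell=(\ell_1,\dots,\ell_k)$, and set
\[
V=\{z\in\C^k : z^n\in\ell(\C^2)\}.
\]
The equation $z^n=\ell(\pi(z))$ defines a finite map $\pi\colon V\to\C^2$, branched along the $k$ lines. At most two coordinates vanish at any point of $V$. So $V$ is smooth, and the group $\mu_d$ of $d$-th roots of unity acts freely on it by scalars. We put $V(R)=V\cap\{|z|\le R\}$, with the form given by $|z|^2$.

The plane $\ell(\C^2)$ is defined by an equation $Az=b$, where $A$ is a $(k-2)\times k$ matrix. Since no two lines are parallel, no nonzero vector of $\ker A$ has two vanishing coordinates. Thus any $k-2$ columns of $A$ are independent, and $0$ is a regular value of $z\mapsto Az^n$ on $\C^k\setminus\{0\}$.

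Let $\cP$ be the vector space of $\mu_d$-invariant polynomial maps $\C^k\to\C^{k-2}$ of degree less than $n$. For $f\in\cP$ put
\[
V_f=\{Az^n+f(z)=0\},\qquad V_f(R)=V_f\cap\{|z|\le R\}.
\]
Let $\cP^0\subset\cP$ consist of the $f$ for which $0$ is a regular value of $Az^n+f$. Then $V=V_{-b}$ and $-b\in\cP^0$. If $d>1$, an invariant map has zero derivative at the origin. So $0\notin V_f$ for $f\in\cP^0$, and $\mu_d$ acts freely on $V_f$.

\begin{lemma}\label{family}
If $f\in\cP^0$ and $R$ is large, then $V_f(R)/\mu_d$ and $V(R)/\mu_d$ are Stein domains and $V_f(R)/\mu_d\prec V(R)/\mu_d$.
\end{lemma}

\begin{proof}
As $R\to\infty$, the maps $R^{-n}\bigl(A(Rz)^n+f(Rz)\bigr)$ converge in $C^1$ near the unit sphere to $Az^n$, uniformly for $f$ in a compact set. The cone $Az^n=0$ is cut out regularly there and is transverse to the sphere. So outside a ball, which can be chosen uniformly, $V_f$ is cut out regularly and is transverse to all spheres centered at $0$.

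It follows that $\cP^0$ is open. Its complement is constructible, and has measure zero by Sard's theorem because $\cP$ contains the constants. So $\cP^0$ is connected. Join $f$ to $-b$ by a path in $\cP^0$ and apply Lemma \ref{compare}(a).
\end{proof}

\subsection{Embedding a Stein domain in a model surface}

\begin{theorem}\label{model}
Let $M$ be a Stein domain with $d\,c_1(M)=0$, where $d\ge1$. There exist $k\ge3$ and a multiple $n\ge2$ of $d$ such that, for all $\ell_1,\dots,\ell_k$ in general position and all large $R$,
\[
M\prec V(R)/\mu_d .
\]
\end{theorem}

\begin{proof}
Write $M=\{\varphi\le c\}$, and let $X=\{\varphi<c'\}$ with $c'$ slightly larger than $c$. This is a Stein surface that retracts onto $M$, so $K_X^{d}$ is holomorphically trivial. A trivialization defines an unramified $\mu_d$-cover $\wX\to X$, possibly disconnected. The sections of $K_X$ are the functions on $\wX$ of weight one, that is, those with $s(\zeta x)=\zeta s(x)$.

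\emph{Step 1: an equivariant embedding.} Choose sections $s_1,\dots,s_r$ of $K_X$ with no common zero. The $s_a^d$ are functions on $X$, so there are holomorphic functions $v_a$ on $X$ with $\sum v_as_a^d=1$. The map
\[
t=(s_1,\dots,s_r,v_1s_1,\dots,v_rs_r)\colon\wX\to\C^{2r}
\]
has weight one, and $1\le r|t|^d$. Let $u$ be a proper holomorphic embedding of $X$ in an affine space. Since $|t|$ is bounded below, $(t,t\otimes u)$ is a proper embedding of $\wX$. Adding zero coordinates, we regard $\wX$ as a closed $\mu_d$-invariant submanifold of $\C^k$, with $k\ge3$ and $k\equiv-1\pmod d$.

\emph{Step 2: equations.} The normal bundle of $\wX$ descends to the bundle $K_X^{\oplus k}/T_X$ on $X$. Its determinant $K_X^{k+1}$ is trivial. As $X$ has the homotopy type of a 2--complex, this bundle is topologically trivial, hence holomorphically trivial. So the conormal bundle of $\wX$ has an invariant frame. By Cartan's Theorem B, the frame consists of the differentials of $k-2$ entire functions vanishing on $\wX$. Averaging over $\mu_d$, we get an invariant holomorphic map $F\colon\C^k\to\C^{k-2}$ that vanishes on $\wX$ and is a submersion along it. In particular, $\wX$ is open and closed in $F^{-1}(0)$.

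\emph{Step 3: perturbation.} Choose a regular value $R'$ of $|z|$ on $\wX$ so that $M$ lies in the interior of
\[
X'=\bigl(\wX\cap\{|z|\le R'\}\bigr)/\mu_d .
\]
By Lemma \ref{compare}(b), $M\prec X'$, where $X'$ carries the form given by $|z|^2$.

Let $F'$ be an invariant holomorphic map that is sufficiently close to $F$ on the ball of radius $R'+1$. By the implicit function theorem, the zero sets of $(1-s)F+sF'$ give a smooth family of Stein domains. It joins $X'$ to a union of components of $\bigl(F'^{-1}(0)\cap\{|z|\le R'\}\bigr)/\mu_d$.

Let $f_0$ be a Taylor polynomial of $F$ that is well within this tolerance, and let $n\ge 2$ be a multiple of $d$ larger than its degree. Given $\ell$, take
\[
F'=f_0+\tau Az^n+e,
\]
where $\tau\ne0$ is small and $e$ is a small generic constant. Then $F'^{-1}(0)=V_f$ with $f=(f_0+e)/\tau\in\cP^0$. By Lemmas \ref{compare}(a) and \ref{family}, for large $R$,
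\[
M\prec X'\prec V_f(R)/\mu_d\prec V(R)/\mu_d. \qedhere
\]
\end{proof}

\begin{remark}
Step 2 is a weak equivariant form of the complete intersection theorem of Forster and Ramspott (see \cite{Fo}). Step 3 is the usual adjacency argument for embedding one Milnor fiber in another, as in \cite{Ke}.
\end{remark}

\section{The geometric constructions}

We now build a closed surface that contains a copy of the model. It is a branched cover of a product of curves. The proof that a suitable branch curve exists is left to the appendix. Throughout this section $k\ge3$, $n\ge2$ and $d\mid n$ are fixed.

\subsection{The branch curve}

For a compact Riemann surface $C$, let $\overline C$ be the conjugate surface. The product $P=C\times\overline C$ has the antiholomorphic involution $\sigma(x,y)=(y,x)$.

\begin{prop}\label{curves}
There are a curve $C$ of genus at least two, smooth curves $B_1,\dots,B_k\subset P$, possibly disconnected, and real affine functions $\ell_1,\dots,\ell_k$ in general position, with the following properties.
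\begin{itemize}
\item[(i)] The divisor $B=\sum B_i$ has normal crossings. Each $B_i$ is $\sigma$-invariant and is an unramified cover of both factors of $P$.
\item[(ii)] There are line bundles $L_i$ with $L_i^{n}\cong\cO_P(B_i)$.
\item[(iii)] There is a holomorphic chart $w=u+iv$ of $P$, with $u,v\in\R^2$, whose image contains a box $\{|u|\le R_1,\ |v|\le\eta_0\}$. In this chart $\sigma$ is complex conjugation and $B_i=\{\ell_i=0\}$. All the points $\ell_i=\ell_j=0$ satisfy $|u|<R_0$, for some $R_0<R_1$.
\item[(iv)] $H^1(P,T_P(-\log B))=0$.
\end{itemize}
\end{prop}

Let $K_1$ and $K_2$ be the pull-backs to $P$ of the canonical classes of the two factors. If $D$ is a component of $B$, then (i) identifies its normal bundle with its tangent bundle. Therefore
\begin{equation}\label{square}
-D^2=K_1\cdot D=K_2\cdot D>0 .
\end{equation}

\begin{lemma}\label{ample}
Let $c_1,\dots,c_k\in[0,1)$ be rational and not all zero. Then $H=K_j+\sum c_iB_i$ is ample for $j=1,2$.
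\end{lemma}

\begin{proof}
If $D$ is a component of $B_i$, then $H\cdot D\ge(1-c_i)K_j\cdot D>0$ by \eqref{square}. Any other irreducible curve $E$ has $K_j\cdot E\ge0$ and $B_i\cdot E\ge0$. If $K_j\cdot E=0$, then $E$ is a fiber and meets every $B_i$. So $H\cdot E>0$ in all cases. Since $H$ is linearly equivalent to a nonzero effective $\Q$-divisor, also $H^2>0$. Nakai's criterion applies.
\end{proof}

\subsection{The surface $S$}

Let $\beta_i$ be a section of $L_i^n$ with divisor $B_i$. In the total space of $L_1\oplus\dots\oplus L_k$, consider
\[
\wS=\{y_1^n=\beta_1,\ \dots,\ y_k^n=\beta_k\},
\]
with its projection $\pi\colon\wS\to P$. This surface is smooth because $B$ has normal crossings. For $a\in\{0,\dots,n-1\}^k$ put $L_a=\sum a_iL_i$, which is numerically $\sum\frac{a_i}{n}B_i$. Then $\pi_*\cO_{\wS}=\bigoplus_aL_a^{-1}$. For $a\ne0$ the bundle $L_a^{-1}$ has no sections, so $\wS$ is connected.

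The canonical class of $\wS$ is $\pi^*\Theta$, where
\[
\Theta=K_1+K_2+\left(1-\tfrac1n\right)B .
\]
By Lemma \ref{ample}, $\Theta$ is ample. At most two of the $y_i$ vanish at any point, so $\mu_d$ acts freely on $\wS$ by multiplying all the $y_i$ by the same scalar. We define
\[
S=\wS/\mu_d .
\]
This is a smooth projective surface with $K_S$ ample. It is finite over $P$, so it contains no rational curve and has $p_g(S)>0$.

\subsection{A copy of the model in $S$}

Let $V$ be the model surface of the functions $\ell_i$ in Proposition \ref{curves}.

\begin{prop}\label{copy}
$V(R)/\mu_d\prec S$ for every large $R$.
\end{prop}

\begin{proof}
\emph{Step 1: a potential on $P$.} Choose a multiple $m$ of $n$ with $m\Theta$ very ample. The involution $\sigma$ lifts to an antilinear involution of $\cO(m\Theta)$. Let $s_0,\dots,s_q$ be a basis of sections fixed by this lift. The Fubini--Study form of this basis, divided by $m$, is a K\"ahler form $\theta$ in the class $\Theta$. Near the real locus $v=0$ we have $\theta=\omega_\psi$, where
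\[
\psi=\frac1m\log\frac{\sum|s_j|^2}{\bigl|\sum s_j^2\bigr|}.
\]
The function $\psi$ is nonnegative and vanishes on $v=0$. As it is strictly plurisubharmonic, its Hessian in the variable $v$ is positive definite there. So there are $c>0$ and $0<\eta\le\eta_0$ such that
\[
\psi\ge c|v|^2\quad\text{and}\quad v\cdot\partial_v\psi\ge c|v|^2
\qquad\text{on } N=\{|u|\le R_1,\ |v|\le\eta\}.
\]
Choose $\delta>0$ with $\delta\le c/4$ and $2\delta R_0^2<c\eta^2$, and set
\[
h_0=\psi+\delta(|u|^2-|v|^2),\qquad h_1=\delta|u|^2+\tfrac c2|v|^2,\qquad h_s=(1-s)h_0+sh_1 .
\]
The function $|u|^2-|v|^2$ is pluriharmonic, so $h_0$ is another potential for $\theta$. The function $h_1$ is defined on all of $\C^2$. On $N$, each $h_s$ is plurisubharmonic and satisfies
\begin{equation}\label{hs}
h_s\ge h_1,\qquad h_s(u,0)=\delta|u|^2,\qquad v\cdot\partial_vh_s>0\ \text{ for } v\ne0 .
\end{equation}
In particular, $\{h_s\le\delta R_0^2\}$ lies in the interior of $N$.

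\emph{Step 2: a K\"ahler form on $\wS$.} Near the convex set $N$, trivialize $L_i$ so that $\beta_i$ becomes $\ell_i$. This identifies the part of $\wS$ over $N$ with the part of $V$ over $N$, equivariantly and with $y_i=z_i$. Give the $L_i$ Hermitian metrics that are standard in these trivializations over $N$, and let
\[
\omega=\pi^*\theta+\varepsilon\,\tfrac{i}{2\pi}\partial\bar\partial\sum\|y_i\|^2 .
\]
The form $\pi^*\theta$ is semipositive, and its kernel at a point is spanned by the directions $\partial/\partial y_i$ with $y_i=0$. The second form is positive on this kernel. Indeed, $\|y_j\|^2$ is locally pulled back from $P$ where $y_j\ne0$, and its Levi form is a positive multiple of $|dy_j|^2$ where $y_j=0$. So for small $\varepsilon>0$ the form $\omega$ is K\"ahler. It descends to a K\"ahler form on $S$ in the class $c_1(K_S)$. Over $N$ we have $\omega=\omega_{\varphi_0}$, where
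\[
\varphi_s=h_s\circ\pi+\varepsilon|z|^2 .
\]
All the functions $\varphi_s$ are strictly plurisubharmonic and $\mu_d$-invariant.

\emph{Step 3: regular values.} We claim that $\delta R_0^2$ is a regular value of $h_s\circ\pi$ on $\pi^{-1}(N)$ for every $s$, and that every number $\ge\delta R_0^2$ is a regular value of $h_1\circ\pi$ on $V$.

Consider a point of one of these level sets, lying over $w=u+iv$. Let $\Pi$ be the intersection of the lines $\ell_i=0$ that contain $w$, with $\Pi=\C^2$ if there are none. The image of $d\pi$ is the tangent space of $\Pi$, and $\Pi$ is the complexification of a real affine subspace.

If $v\ne0$, the vector $iv$ is tangent to $\Pi$, and $h_s$ has positive derivative along it by \eqref{hs}. If $v=0$, then $|u|\ge R_0$. In that case $\Pi$ is either $\C^2$ or a line that meets the disk $|u|<R_0$, so $\delta|u|^2$ is not critical at $u$ on the real part of $\Pi$. This proves the claim.

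\emph{Step 4: the embedding.} Fix $R$, and choose $c_1>\delta R_0^2$ larger than the maximum of $h_1\circ\pi$ on $V(R)$. By Step 3 and compactness, the following hold for small $\varepsilon$:
\begin{itemize}
\item the sets $W_s=\{\varphi_s\le\delta R_0^2\}\subset\pi^{-1}(N)$ form a smooth family of Stein domains;
\item $\varphi_1$ has no critical value in $[\delta R_0^2,c_1]$ on $V$;
\item $V(R)\subset\{\varphi_1<c_1\}$.
\end{itemize}
Part (b) of Lemma \ref{compare}, followed by two applications of part (a), gives
\[
V(R)/\mu_d\ \prec\ \{\varphi_1\le c_1\}/\mu_d\ \prec\ W_1/\mu_d\ \prec\ W_0/\mu_d\ \subset\ (S,\omega). \qedhere
\]
\end{proof}

\begin{remark}
Covers of a product of curves branched along graphs go back to Atiyah and Kodaira \cite{At,Kod}, and rigid examples of this type appear in \cite{CR}. For rigid covers branched along lines, see \cite{BC}. What we add is the local pattern of Proposition \ref{curves}(iii). Symplectically, the $k$ branches behave as if they could be pushed through a common point. Holomorphically, they cannot move at all.
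\end{remark}

\section{Computation of deformations and degenerations}

\begin{theorem}\label{rigid}
$H^1(S,T_S)=0$.
\end{theorem}

\begin{proof}
Since $\wS\to S$ is unramified, it suffices to treat $\wS$. We use Pardini's decomposition \cite[Proposition 4.1]{Par},
\[
\pi_*T_{\wS}=\bigoplus_aT_P(-\log B_a)\otimes L_a^{-1},\qquad B_a=\sum_{a_i\ne n-1}B_i .
\]
It can be checked in one variable. If $x=y^n$, the vector fields in $y$ are generated over the functions of $x$ by $y^a\,x\partial_x$ for $0\le a\le n-2$ and by $y^{n-1}\partial_x$.

The summand with $a=0$ has no $H^1$, by Proposition \ref{curves}(iv). For $a\ne0$ there is an exact sequence
\[
\bigoplus_{D\subset B_a}H^0\bigl(D,\cO_D(D)\otimes L_a^{-1}\bigr)\to H^1\bigl(T_P(-\log B_a)\otimes L_a^{-1}\bigr)\to H^1\bigl(T_P\otimes L_a^{-1}\bigr),
\]
where $D$ runs over the components of $B_a$. If $D\subset B_i$, the line bundle on the left has degree at most $(1-a_i/n)D^2$, which is negative by \eqref{square}. So the left term vanishes. The bundle $T_P\otimes L_a^{-1}$ is the sum of the duals of $K_1+L_a$ and $K_2+L_a$. Both are ample by Lemma \ref{ample}, so the right term vanishes by Kodaira's theorem.
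\end{proof}

Thus $S$ is an isolated point of Gieseker's moduli space \cite{Gi}. A smooth surface that is deformation equivalent to $S$ is minimal and has canonical model $S$, so it is isomorphic to $S$.

\begin{theorem}\label{nodegen}
Consider a flat projective family over a disk whose fibers over $t\ne0$ are smooth and deformation equivalent to $S$. If the central fiber $S_0$ is normal and has only rational singularities, then $S_0\cong S$.
\end{theorem}

\begin{proof}
By choosing a curve through $[S_0]$ in the Hilbert scheme, we may assume that the family $\mathcal S\to Z$ is algebraic, with $Z$ a smooth curve. Its smooth fibers are isomorphic to $S$, and $\operatorname{Aut}(S)$ is finite. So after a finite base change, the normal threefold $\mathcal S$ is birational over $Z$ to $S\times Z$.

Let $\widetilde S_0\to S_0$ be the minimal resolution. By rationality of the singularities and semicontinuity,
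\[
p_g(\widetilde S_0)=h^2(\cO_{S_0})\ge p_g(S)>0 .
\]
So $S_0$ is not ruled. A divisor that is exceptional over a smooth variety is ruled, by Abhyankar's lemma \cite[VI.1.2]{Kol}. Therefore $S_0$ maps birationally onto $S\times\{0\}$. Since $S$ is minimal of general type, $\widetilde S_0$ is obtained from $S$ by a sequence of $p\ge0$ blow-ups.

The exceptional set of $\widetilde S_0\to S_0$ consists of trees of rational curves. Let $p'$ be the number of these curves. As $S$ has no rational curves, they are among the $p$ curves contracted in $S$. The Euler characteristics therefore satisfy
\[
e(S_0)=e(S)+p-p'\ge e(S).
\]
On the other hand, $e(S)=e(S_0)+\sum_x(e(M_x)-1)$, where $M_x$ is the Milnor fiber at the singular point $x$. Each $M_x$ has the homotopy type of a connected 2--complex and has $b_1=0$ \cite{GrSt}, so $e(M_x)\ge1$. It follows that $p=p'$. The normal surfaces $S_0$ and $S$ are then obtained by contracting the same curves of $\widetilde S_0$, so they are isomorphic.
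\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (c) implies (b). If (b) holds, then over $\R$ the class $c_1(M)$ is the restriction of $-[\omega]$, which vanishes because $\omega$ is exact on $M$. This gives (a).

Assume (a), and choose $d\ge1$ with $d\,c_1(M)=0$. Theorem \ref{model} provides $k$ and $n$, and Section 3 provides $\ell$ and $S$. By Theorem \ref{model} and Proposition \ref{copy},
\[
M\prec V(R)/\mu_d\prec S
\]
for large $R$. Theorems \ref{rigid} and \ref{nodegen} give the remaining assertions of (c).
\end{proof}

In the corollaries, a \emph{rigid surface} means a surface as in Theorem \ref{main}(c). We use the fact that every Weinstein domain is homotopic to a Stein domain \cite{CE}.

\begin{corollary}
There is a rigid surface containing a Lagrangian sphere. This sphere is not a vanishing cycle of any nodal degeneration.
\end{corollary}

\begin{proof}
Take $M$ to be the disk cotangent bundle of $S^2$. Nodes are rational singularities, so by Theorem \ref{nodegen} the surface has no nodal degenerations.
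\end{proof}

\begin{corollary}
Let $\Gamma$ be a Wahl type tree or, more generally, the resolution graph of a singularity with a smoothing whose Milnor fiber $M$ is a rational homology ball. Then some rigid surface $S$ contains $M$ symplectically. It is the symplectic rational blow-down along $\Gamma$ of a closed symplectic 4--manifold, but it is not a smoothing of any surface whose singularities are of type $\Gamma$.
\end{corollary}

\begin{proof}
The group $H^2(M;\Z)$ is finite, so Theorem \ref{main} applies. The boundary of $M$ is the link of the singularity with its canonical contact structure. The plumbing of $\Gamma$ is a convex filling of the same contact manifold \cite{GaSt,PaSt}. Replacing $M$ by a small copy of the plumbing gives the required symplectic manifold. Singularities with such smoothings are rational \cite{SSW}, so the last assertion follows from Theorem \ref{nodegen}.
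\end{proof}

Theorem \ref{main} applies equally to the Stein rational balls of \cite{BPS} and to all contractible Stein domains.

\begin{corollary}
There is a rigid surface $S$ whose symplectomorphism group acts on $H_2(S;\Z)$ with infinite image. The monodromy of every smooth projective family with fiber $S$ is finite.
\end{corollary}

\begin{proof}
Let $M$ be the plumbing of ten copies of $T^*S^2$ along the tree $E_{10}$. It has $c_1=0$, and its intersection form is unimodular, so $H_2(M)$ injects into $H_2(S)$. The Dehn twists along the ten spheres act as reflections, and these generate the infinite Coxeter group of $E_{10}$. On the other hand, a smooth family with fiber $S$ is locally trivial, with the finite structure group $\operatorname{Aut}(S)$.
\end{proof}

\section{Appendix: correspondences on Shimura curves}

We prove Proposition \ref{curves}. For the facts on quaternion algebras used here, see \cite{MR}.

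\subsection{The curves $B_i$}

Let $\mathfrak A$ be an indefinite quaternion division algebra over $\Q$, and let $\mathfrak O\subset\mathfrak A$ be an order. Denote the conjugate, reduced norm and reduced trace of $g$ by $\bar g$, $\nu(g)$ and $\operatorname{tr}g$. Through $\mathfrak A\otimes\R\cong M_2(\R)$, the group $\mathfrak A^*$ acts by isometries on the hyperbolic plane $\mathbb H$. The elements of norm one in $\mathfrak O$ form a cocompact lattice. An element of trace zero and negative norm acts as a reflection, and the mirrors of these reflections are dense in the space of geodesics.

We can therefore choose reflections $r_1,\dots,r_k\in\mathfrak O$ whose mirrors cross pairwise, with no three through a point. We also require the rotation $r_1r_2$ to have infinite order. This excludes only finitely many angles $\alpha$ between the first two mirrors, because $\cos^2\alpha$ is rational.

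For a large prime $p$, let $\Lambda$ be the group of elements of $\mathfrak O$ of norm one that are congruent to $1$ modulo $p$. It is a torsion-free cocompact Fuchsian group, and it is commensurated by the $r_i$. Put $\cR_i=\Lambda r_i\Lambda$. The elements of $\cR_i$ have norm $\nu_i=\nu(r_i)$ and are congruent to $r_i$ modulo $p$. For $g\in\cR_i$, the graph
\[
G_g=\{(x,gx)\}\subset\mathbb H\times\overline{\mathbb H}
\]
is a complex curve. Two such graphs $G_g$ and $G_{g'}$ meet exactly when $\bar gg'$ has a fixed point in $\mathbb H$. If they are distinct, they meet transversely. For large $p$ we have the following.

\emph{(1) Distinct graphs from the same $\cR_i$ are disjoint.} If $g,g'\in\cR_i$, then $\bar gg'$ has norm $\nu_i^2$, and its trace is an integer congruent to $2\nu_i$ modulo $p$. When $p>4|\nu_i|$ this forces $|\operatorname{tr}\bar gg'|\ge2|\nu_i|$. So $\bar gg'$ is not elliptic, and it has a fixed point only if it is a scalar.

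\emph{(2) Graphs from different $\cR_i$ are distinct, and there are no triple points.} Let $i,j,l$ be distinct. The rotations $\bar r_ir_j$ and $\bar r_ir_l$ have different centers, so they do not commute in $\mathfrak O$. For large $p$ they do not commute modulo $p$. Hence $\bar gg'$ and $\bar gg''$ do not commute for any $g\in\cR_i$, $g'\in\cR_j$ and $g''\in\cR_l$. So neither is a scalar, and they have no common fixed point.

\emph{(3) A compact set $Y\subset\mathbb H\times\overline{\mathbb H}$, fixed before $p$, embeds in the quotient by $\Lambda\times\Lambda$, and $G_{r_i}$ is the only graph from $\cR_i$ that can meet it.} Indeed, only finitely many elements of $\mathfrak O$ of a given norm move a given compact subset of $\mathbb H$ to meet another. These elements are pairwise incongruent modulo a large prime.

Let $C_0=\mathbb H/\Lambda$. By (1) and (2), the graphs from $\cR_i$ project to a smooth compact curve $B_i^0\subset C_0\times\overline{C_0}$, and $\sum B_i^0$ has normal crossings. Each $B_i^0$ is unramified over both factors. It is invariant under the exchange of the factors, because $\cR_i$ is closed under inversion up to scalars.

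Let $C\to C_0$ be the cover associated with $\pi_1(C_0)\to H_1(C_0;\Z/n)$, and let $B_i$ be the preimage of $B_i^0$ in $P=C\times\overline C$. This proves (i).

The cover $C\to C_0$ induces the zero map on $H^1$ and on $H^2$ with coefficients in $\Z/n$. By the K\"unneth formula, the class of $B_i$ is divisible by $n$ in $H^2(P;\Z)$. The quotient is an integral class of type $(1,1)$, and $\operatorname{Pic}^0(P)$ is divisible. This proves (ii).

\subsection{The chart}

Take $\mathbb H$ to be the unit disk, and use the holomorphic coordinates $(x,\zeta)=(x,\bar y)$ on $\mathbb H\times\overline{\mathbb H}$. Put
\[
w=\left(\frac{x+\zeta}{1+x\zeta},\ \frac{x-\zeta}{i(1+x\zeta)}\right).
\]
Then $w\circ\sigma=\bar w$. On the real locus $\zeta=\bar x$, the map $w$ is the diffeomorphism from the Poincar\'e disk to the Klein disk. So it is a holomorphic chart near any compact part of the real locus.

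A geodesic has an equation $a(1+|x|^2)+\bar bx+b\bar x=0$ with $a$ real. The graph of the reflection in it is
\[
a(1+x\zeta)+\bar bx+b\zeta=0,\quad\text{that is,}\quad a+(\operatorname{Re}b)\,w_1+(\operatorname{Im}b)\,w_2=0 .
\]
Thus $G_{r_i}=\{\ell_i(w)=0\}$ for real affine functions $\ell_i$, and these are in general position by the choice of the mirrors. Choose $R_0<R_1<1$ so that all crossings of the mirrors lie in $|u|<R_0$, and choose $\eta_0$ small. Applying (3) to a compact neighborhood of the box $\{|u|\le R_1,\ |v|\le\eta_0\}$ proves (iii).

\subsection{Rigidity of the pair $(P,B)$}

The normal bundle $N_D$ of a component $D$ of $B$ has negative degree, so it has no sections. Hence $H^1(T_P(-\log B))$ is the kernel of
\[
H^1(P,T_P)=H^1(C,T_C)\oplus H^1(\overline C,T_{\overline C})\longrightarrow\bigoplus_DH^1(D,N_D).
\]
Under the identification $N_D\cong T_D$, this map sends $(\xi_1,\xi_2)$ to the differences $p_2^*\xi_2-p_1^*\xi_1$, where $p_1$ and $p_2$ are the two projections of $D$.

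Represent $\xi_1$ and $\xi_2$ by harmonic Beltrami differentials, with lifts $\mu_1$ to $\mathbb H$ and $\mu_2$ to $\overline{\mathbb H}$. The projections of $D$ are local isometries, so they pull back harmonic representatives to harmonic representatives. If $(\xi_1,\xi_2)$ is in the kernel, then the components covered by $G_{r_1}$ and $G_{r_2}$ give
\[
r_1^*\mu_2=\mu_1=r_2^*\mu_2 .
\]
So $\mu_1$ is invariant under the rotation $r_1r_2$, and so is the corresponding holomorphic quadratic differential. In a disk coordinate $t$ centered at the fixed point, the rotation is $t\mapsto\lambda t$, where $\lambda$ is not a root of unity. It multiplies $t^j\,dt^2$ by $\lambda^{j+2}\ne1$. Therefore $\mu_1=0$, and then $\mu_2=0$. This proves (iv). \qed

\end{document}
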